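\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Whitney spaces without bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Cantor set $K\subset\mathbb{R}$ for which the nuclear Fr\'echet space $C^\infty(K)$ of Whitney functions fails the bounded approximation property, and hence has no Schauder basis. We then show that for a typical compact subset of $\mathbb{R}^n$ this space has the bounded approximation property but still has no basis. A basis can also fail to exist on a sequence of intervals and on a closed Jordan domain. The proofs use polynomial interpolation on an interval whose two children carry clusters of very different sizes.
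\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main results}

The questions of whether every nuclear Fr\'echet space has a basis, or at least the bounded approximation property, go back to Grothendieck \cite{Gro}. The first was answered negatively by Mityagin and Zobin \cite{MiZo}, see also \cite{DjMi}, and the second by Dubinsky \cite{Dub}, see also \cite{Vog1}. These counterexamples were built for the purpose, as were the later spaces of smooth functions in \cite{Vog2} and \cite{Vog3}. The space of real analytic functions has no basis \cite{DoVo}, but it is not metrizable.

For the classical spaces $C^\infty(K)$ of smooth functions on a compact set, the known results are positive. Bases were found by Mityagin \cite{Mit} for an interval and by Zeriahi \cite{Zer} for sets with the Markov property. Goncharov found bases for certain sequences of intervals \cite{Gon1}, for graduated sharp cusps \cite{Gon2} and for Cantor-type sets \cite{Gon3}. These papers also discuss the search for a concrete function space without a basis. To our knowledge it has remained open, in every dimension, whether $C^\infty(K)$ always has a basis, and whether it always has the bounded approximation property. We answer both questions negatively, already on the line.

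Our projections and interpolation functionals are related to the construction by Rahm, Sawyer and Wick \cite{RaSaWi} of Alpert's wavelets \cite{Alp} for general measures. Three properties of their functions have counterparts here:
\begin{enumerate}
\item They exist for every measure, and so for measures carried by an arbitrary compact set.
\item They have vanishing moments, to which additional moment conditions can be added. Pairing them with a smooth function therefore gains a high power of the length of the interval.
\item They are governed by the moment matrices of the two children, which may degenerate independently.
\end{enumerate}
When the moment matrices are well conditioned, the Alpert projections approximate the identity of $C^\infty(K)$. When they degenerate at very different rates on the two children, the vanishing moments turn out to constrain every operator on $C^\infty(K)$.

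For a compact set $K\subset\mathbb{R}^n$, let $C^\infty(K)$ be the space of restrictions to $K$ of smooth functions, with the norms
\begin{equation*}
\|f\|_p\equiv\inf\left\{\|F\|_{C^p(\mathbb{R}^n)}:F\in C_c^\infty(\mathbb{R}^n),\ F|_K=f\right\},\qquad p=0,1,2,\dots
\end{equation*}
This is a quotient of $C^\infty(\mathbb{R}^n)$, and hence a nuclear Fr\'echet space. If every smooth function vanishing on $K$ has all its derivatives vanishing on $K$, then $C^\infty(K)$ is the space $\mathcal{E}(K)$ of Whitney jets \cite{Whi}. This is so for perfect subsets of $\mathbb{R}$ and for closures of open sets.

A Fr\'echet space has the \emph{bounded approximation property} if some equicontinuous net of finite rank operators converges pointwise to the identity. Every Fr\'echet space with a Schauder basis has this property, and so do its complemented subspaces.

Set $\ell_w\equiv 2^{-w!}$. Call $[0,\ell_2]$ a \emph{cell of index} $2$. A cell of index $w$ is a closed interval of length $\ell_w$, and it has two children. The left child shares its left endpoint and has index $w+1$. The right child shares its right endpoint and has index $2w$. Let $K_0$ be the Cantor set of points that lie in a cell of every generation. Here is our first main result.

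\begin{theorem}[Failure of bounded approximation]\label{main1}
The space $C^\infty(K_0)=\mathcal{E}(K_0)$ does not have the bounded approximation property. In particular, it is not isomorphic to a complemented subspace of any Fr\'echet space with a basis.
\end{theorem}

The same follows for $K_0\times[0,1]^{n-1}\subset\mathbb{R}^n$, whose space contains $C^\infty(K_0)$ as a complemented subspace.

Our second main result shows that the absence of a basis is the usual situation. A property holds for a \emph{typical} compact set if it holds on a dense $G_\delta$ in the space of nonempty compact subsets of $\mathbb{R}^n$ with the Hausdorff metric.

\begin{theorem}\label{main2}
Let $n\geq1$.
\begin{enumerate}
\item For a typical compact set $K\subset\mathbb{R}^n$, the space $C^\infty(K)=\mathcal{E}(K)$ has the bounded approximation property and has no basis.
\item There is a set $K\subset\mathbb{R}$, consisting of a sequence of closed intervals and their limit point, for which $\mathcal{E}(K)$ has no basis.
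\item There is a Jordan domain $\Omega\subset\mathbb{R}^2$ with rectifiable boundary for which $\mathcal{E}(\overline{\Omega})$ has no basis.
\end{enumerate}
\end{theorem}

Two ideas come from the earlier counterexamples. As in \cite{Dub} and \cite{Vog1}, we use the fact that a finite rank operator is controlled by the first norm of the space. As in \cite{MiZo} and \cite{DjMi}, the obstruction to a basis is that rank one operators cannot respect three incompatible scales of norms.

Section 2 recalls the Alpert functions and treats their nondegenerate and degenerate cases. Theorem \ref{main1} is proved in Section 3, and Theorem \ref{main2} in Section 4. For a polynomial $f$ we write $|f|$ for the largest modulus of its coefficients. We say that $f$ \emph{vanishes to order $b$} at $z$ if it is divisible by $(x-z)^b$.

\section{Weighted Alpert functions}

Let $\mu$ be a measure, $Q$ a cube and $k\in\mathbb{N}$. Following \cite{RaSaWi}, let $\mathbb{E}^\mu_{Q;k}$ be the orthogonal projection in $L^2(\mathbf{1}_Q\mu)$ onto the polynomials of degree less than $k$. The Alpert space $L^2_{Q;k}(\mu)$ consists of the functions that are polynomials of degree less than $k$ on each child of $Q$ and are annihilated by $\mathbb{E}^\mu_{Q;k}$. We consider only two extreme cases, and we prove what we use.

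\subsection{The nondegenerate case}

Let $\lambda_k,\eta_k>0$ be small constants, depending on $k$ and $n$, to be fixed in the next proof.

\begin{definition}
A compact set $K$ is \emph{$k$-regular} if there are finitely many closed cubes $Q_i$, of a common side $\ell<\lambda_k$, with the following properties. The cubes $3Q_i$ are disjoint, the interiors of the $2Q_i$ cover $K$, and every point of every $Q_i$ is at distance less than $\eta_k\ell$ from $K$.
\end{definition}

\begin{proposition}\label{regular}
If $K$ is $k$-regular for every $k\geq2$, then $C^\infty(K)=\mathcal{E}(K)$, and this space has the bounded approximation property.
\end{proposition}

\begin{proof}
In each $Q_i$ take a uniform grid with $k$ points on a side. Move each grid point by less than $\eta_k\ell$ to a point of $K$, and let $\mu$ be counting measure on the resulting set.

If $\eta_k$ is small enough, the moment matrix of $\mu$ on $2Q_i$, rescaled to the unit cube, is bounded below by a constant depending only on $k$ and $n$. So $\mathbb{E}_iF\equiv\mathbb{E}^\mu_{2Q_i;k}F$ is a well defined polynomial, bounded on $3Q_i$ by $C_k\sup_{K\cap2Q_i}|F|$. Since $\mathbb{E}_i$ reproduces Taylor polynomials of degree $p<k$, we have
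\begin{equation}\label{jackson}
|\partial^\alpha(F-\mathbb{E}_iF)|\leq C_k\ell^{p+1-|\alpha|}\|F\|_{C^{p+1}}\quad\text{on }3Q_i,\qquad|\alpha|\leq p<k.
\end{equation}

Define $T_kf\equiv\mathbb{E}_if$ on $K\cap2Q_i$. Multiply $F-\mathbb{E}_iF$ by a cutoff that equals $1$ on $2Q_i$ and is supported in $3Q_i$, and sum over $i$. If $\lambda_k$ is small enough, this gives $\|f-T_kf\|_p\leq k^{-1}\|f\|_{p+1}$ for $p<k$. Hence the finite rank operators $T_k$ converge pointwise to the identity, and they are equicontinuous by the Banach--Steinhaus theorem.

If $F|_K=0$, then $\mathbb{E}_iF=0$. Letting $k\to\infty$ in \eqref{jackson} shows that all derivatives of $F$ vanish on $K$.
\end{proof}

\subsection{The degenerate case}

Now let $n=1$, and suppose that $\mu$ concentrates near a point $0$ of the left child and a point $z$ of the right child. In the limit, polynomial densities on the children become combinations of derivatives of $\delta_0$ and $\delta_z$. Alpert functions become those combinations that have vanishing moments. The interpolation functional in the proof of the following lemma has the same form.

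\begin{lemma}\label{twopoint}
Let $N,N'\geq0$, $s=N+N'$ and $0<z\leq1$. Suppose that $\|F\|_{C^s}\leq U$ and
\begin{equation*}
|F^{(i)}(0)|\leq Uz^{s-i}\ \text{ for }i<N,\qquad|F^{(i)}(z)|\leq Uz^{s-i}\ \text{ for }i<N'.
\end{equation*}
Then $|F^{(j)}(0)|\leq C_sUz^{s-j}$ for all $j<s$.
\end{lemma}

\begin{proof}
A polynomial of degree less than $s$ is determined by its derivatives of order less than $N$ at $0$ and of order less than $N'$ at $1$. By scaling, there are constants $\alpha_i,\beta_i$, independent of $z$, such that
\begin{equation*}
\Lambda F\equiv F^{(j)}(0)-\sum_{i<N}\alpha_iz^{i-j}F^{(i)}(0)-\sum_{i<N'}\beta_iz^{i-j}F^{(i)}(z)
\end{equation*}
annihilates all such polynomials. Subtracting the Taylor polynomial of $F$ at $0$ gives $|\Lambda F|\leq C_sUz^{s-j}$. The two sums satisfy the same bound by hypothesis.
\end{proof}

\section{A Cantor set without bounded approximation}

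In this section $K=K_0$. Since $K$ is perfect, $f^{(j)}(x)$ is well defined for $f\in C^\infty(K)$ and $x\in K$, and $|f^{(j)}(x)|\leq\|f\|_j$. The endpoints of every cell belong to $K$. We write $x_I$ for the left endpoint of the cell $I$.

Let $\mathcal{T}$ be an equicontinuous family of finite rank operators on $C^\infty(K)$. There are constants $C_p$ and a nondecreasing function $q(p)\geq p$ such that
\begin{equation}\label{equi}
\|Tf\|_p\leq C_p\|f\|_{q(p)},\qquad T\in\mathcal{T}.
\end{equation}
Implied constants in this section depend only on $q$ and the $C_p$. They never depend on $T$ or on the cell.

\subsection{Parameters and good cells}

Define
\begin{equation*}
a\equiv q(0)+1,\qquad b_0\equiv q(a)+1,\qquad b_i\equiv b_0+ia,\qquad N_i\equiv i(a+1).
\end{equation*}
Then $b_0>a$ and $N_i-b_i=i-b_0$. Put $m\equiv2b_0$, choose $G\geq m$ with $b_G>q(N_m)$, and set
\begin{equation*}
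b_*\equiv b_G+b_m,\qquad N_*\equiv N_G+N_m,\qquad D\equiv b_*+b_0.
\end{equation*}
The choice of $m$ gives
\begin{equation}\label{count}
N_*-D=G-b_0.
\end{equation}
Let $\mathcal{S}$ consist of the pairs $(b_i,N_i)$ for $0\leq i\leq G$, together with $(b_*,N_*)$. All polynomials in this section have degree at most $D$.

\begin{definition}
Fix $T\in\mathcal{T}$. A cell $I$ is \emph{good} for $T$ if
\begin{equation*}
\left|\left(T\left[(x-x_I)^r\mathbf{1}_I\right]\right)^{(j)}(x_I)\right|\leq|I|^{1/2}
\end{equation*}
whenever $(b,N)\in\mathcal{S}$, $b\leq r\leq D$ and $j<N$.
\end{definition}

We will show that all sufficiently deep cells are good, and that goodness passes from children to parents.

Let $I$ be a cell of index $w\geq3$ whose parent has length $\rho$. Then $\rho\geq\ell_{w-1}=|I|^{1/w}$ and $\operatorname{dist}(I,K\setminus I)\geq\rho/2\geq2|I|$. We can cut off a polynomial $f$ at distance comparable to $\rho$ from $I$, or at distance $|I|$. This gives, for each fixed $s$,
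\begin{align}
\|f\mathbf{1}_I\|_s&\lesssim\rho^{-s}|f|,\label{cut1}\\
\|f\mathbf{1}_I\|_s&\lesssim|I|\,|f|\qquad\text{if $f$ vanishes to order $s+1$ at $x_I$.}\label{cut2}
\end{align}
Up to constants, $|f|$ does not depend on the point of $[0,1]$ about which $f$ is expanded.

\begin{lemma}\label{deep}
For each $T\in\mathcal{T}$, all cells of sufficiently large index are good for $T$.
\end{lemma}

\begin{proof}
The norms $\|\cdot\|_0$ and $\|\cdot\|_{N_*}$ are equivalent on the finite dimensional range of $T$. Hence $\|Tf\|_{N_*}\leq C_T\|f\|_{q(0)}$ for some constant $C_T$. For $f=(x-x_I)^r\mathbf{1}_I$ with $b_0\leq r\leq D$, the right side is $O(C_T|I|)$ by \eqref{cut2}. This is at most $|I|^{1/2}$ once $|I|$ is small.
\end{proof}

The threshold in Lemma \ref{deep} depends on $T$. The threshold in the next proposition does not.

\begin{proposition}\label{step}
There is $w_0$, depending only on $q$ and the $C_p$, with the following property. If $T\in\mathcal{T}$, the cell $I$ has index $w\geq w_0$, and both children of $I$ are good for $T$, then $I$ is good for $T$.
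\end{proposition}

\subsection{Estimates on one cell}

Translate so that $I=[0,h]$. Its children are $I_-=[0,\varepsilon]$ and $I_+=[z,h]$, where
\begin{equation*}
\varepsilon=\ell_{w+1}=h^{w+1},\qquad\delta\equiv h-z=\ell_{2w}\leq\varepsilon,\qquad h/2\leq z\leq h.
\end{equation*}
Assume that both children are good and that $w$ is large. For a polynomial $f$ put
\begin{equation*}
S_\pm f\equiv T(f\mathbf{1}_{I_\pm}),\qquad Sf\equiv S_-f+S_+f=T(f\mathbf{1}_I).
\end{equation*}
By \eqref{equi} and \eqref{cut1}, if $w\geq4q(N_*)$ then
\begin{equation}\label{smooth}
\|Sf\|_{N_*}\lesssim h^{-1/4}|f|,\qquad\|S_+f\|_{N_*}\lesssim h^{-q(N_*)}|f|.
\end{equation}
Call a quantity \emph{negligible} if it is $O(h^{N_*}|f|)$.

\begin{lemma}\label{local}
The following hold when $w$ is large.
\begin{enumerate}
\item Let $(b,N)\in\mathcal{S}$ and $j<N$. If $f$ vanishes to order $b$ at $0$, then $(S_-f)^{(j)}(0)$ is negligible. If $f$ vanishes to order $b$ at $z$, then $(S_+f)^{(j)}(z)$ is negligible.
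\item Let $p\leq N_*$. If $f$ vanishes to order $q(p)+1$ at $0$, then $\|S_-f\|_p$ is negligible. If $f$ vanishes to order $q(p)+1$ at $z$, then $\|S_+f\|_p$ is negligible.
\item If $f$ vanishes to order $a$ at $z$, then $(S_+f)^{(j)}(0)$ is negligible for all $j<N_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the goodness of the children, since $\delta^{1/2}\leq\varepsilon^{1/2}\leq h^{N_*}$. Part (2) follows from \eqref{equi} and \eqref{cut2}.

Part (3) is where the asymmetry of $K$ is used. By \eqref{equi} with $p=0$ and \eqref{cut2}, we have $|S_+f|\lesssim\delta|f|$ on $K$. The points $\ell_{w+1},\dots,\ell_{w+N_*}$ are right endpoints of cells, so they lie in $K\cap I_-$. When $w>N_*$, their mutual distances are at least $\ell_{2w-1}/2=\delta^{1/(2w)}/2$. The divided difference of $S_+f$ on $j+1$ of these points is therefore
\begin{equation*}
O\left(\delta^{1-j/(2w)}|f|\right)=O\left(\delta^{1/2}|f|\right).
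\end{equation*}
It differs from $(S_+f)^{(j)}(0)/j!$ by $O(\varepsilon\|S_+f\|_{j+1})$, which is $O(\varepsilon h^{-q(N_*)}|f|)$ by \eqref{smooth}. Both quantities are negligible for large $w$.
\end{proof}

The next lemma transfers information from the left child to the right child. It applies to polynomials that vanish only to the low order $a$.

\begin{lemma}\label{transfer}
Let $P$ be a polynomial with $|P|\lesssim1$ that vanishes to order $a$ at $1$, and let $f(x)=P(x/z)$. Then
\begin{equation*}
|(S_+f)^{(j)}(z)|\lesssim h^{G-b_0-j-1/4},\qquad0\leq j\leq a.
\end{equation*}
\end{lemma}

\begin{proof}
Choose $R$ of degree less than $D=b_*+b_0$, with $|R|\lesssim1$, such that $R$ vanishes to order $b_*$ at $0$ and $P-R$ vanishes to order $b_0$ at $1$. Put $g(x)=R(x/z)$. Then $|f|+|g|\lesssim h^{-D}$. Also $g$ vanishes to order $b_*$ at $0$ and to order $a$ at $z$.

By parts (1) and (3) of Lemma \ref{local}, the derivatives of $Sg$ at $0$ of order less than $N_*$ are $O(h^{N_*-D})$. Taylor's formula and \eqref{smooth} then give
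\begin{equation*}
|(Sg)^{(j)}(z)|\lesssim h^{N_*-D-j-1/4},\qquad j\leq a.
\end{equation*}
Since $b_*\geq b_0=q(a)+1$, part (2) with $p=a$ gives
\begin{equation*}
\|S_-g\|_a+\|S_+(f-g)\|_a\lesssim h^{N_*-D}.
\end{equation*}
Now use $S_+f=Sg-S_-g+S_+(f-g)$ and \eqref{count}.
\end{proof}

\subsection{Proof of Proposition \ref{step}}

Let $(b,N)\in\mathcal{S}$ and $b\leq r\leq D$. It suffices to find a polynomial $f$ such that
\begin{equation}\label{goal}
|f-x^r|\lesssim h\qquad\text{and}\qquad|(Sf)^{(j)}(0)|\lesssim h^{3/4}\ \text{ for }j<N.
\end{equation}
Indeed, \eqref{smooth} then gives $|(Sx^r)^{(j)}(0)|\lesssim h^{3/4}$, and this is at most $h^{1/2}$ when $w$ is large.

In both cases below the first condition in \eqref{goal} is clear. We obtain the second by applying Lemma \ref{twopoint}, with $U\approx h^{-1/4}$, to an extension of $Sf$ of nearly minimal $C^{N_*}$ norm.

\medskip
\noindent\textbf{Case 1: the pair $(b_*,N_*)$.} Take $f=x^{r-b_m}(x-z)^{b_m}$. It vanishes to order $b_G$ at $0$ and to order $b_m\geq a$ at $z$.

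At $0$, the derivatives of order less than $N_G$ are negligible for $S_-f$ by part (1) of Lemma \ref{local}, and for $S_+f$ by part (3).

At $z$, the derivatives of order less than $N_m$ are negligible for $S_+f$ by part (1). They are negligible for $S_-f$ by part (2), because $b_G>q(N_m)$.

Lemma \ref{twopoint} with $N=N_G$ and $N'=N_m$ gives $|(Sf)^{(j)}(0)|\lesssim h^{N_*-j-1/4}$ for $j<N_*$. This proves \eqref{goal}.

\medskip
\noindent\textbf{Case 2: the pairs $(b_i,N_i)$.} There is nothing to prove for $i=0$, since $N_0=0$. For $1\leq i\leq G$ take
\begin{equation*}
f=x^{r-a}(x-z)^a=z^rP(x/z),\qquad P(y)=y^{r-a}(y-1)^a.
\end{equation*}
This polynomial vanishes to order $b_{i-1}\geq b_0$ at $0$.

At $0$, the derivatives of $Sf$ of order less than $N_{i-1}$ are negligible, by parts (1) and (3) of Lemma \ref{local}.

At $z$, the derivatives of $S_-f$ of order $j\leq a$ are negligible by part (2). For $S_+f$, Lemma \ref{transfer} gives
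\begin{equation*}
|(S_+f)^{(j)}(z)|\lesssim h^{r+G-b_0-j-1/4}\leq h^{N_i-j-1/4},\qquad j\leq a,
\end{equation*}
because $r+G-b_0\geq b_i+i-b_0=N_i$.

Lemma \ref{twopoint} with $N=N_{i-1}$ and $N'=a+1$ gives $|(Sf)^{(j)}(0)|\lesssim h^{N_i-j-1/4}$ for $j<N_i$. This proves \eqref{goal}, and with it Proposition \ref{step}.

\subsection{Proof of Theorem \ref{main1}}

Let $T\in\mathcal{T}$. Children have larger index than their parent. So Lemma \ref{deep}, Proposition \ref{step} and downward induction on the index show that every cell of index at least $w_0$ is good for $T$.

Fix such a cell $I$, independently of $T$. Put $r=b_G$ and $f=(x-x_I)^r\mathbf{1}_I$. Since $G>b_0$, we have $r<N_G$. Therefore
\begin{equation*}
|(Tf)^{(r)}(x_I)|\leq|I|^{1/2}\leq\tfrac12\quad\text{for all }T\in\mathcal{T},\qquad\text{while}\qquad f^{(r)}(x_I)=r!.
\end{equation*}
Thus $\|Tf-f\|_r\geq\frac12$ for every $T\in\mathcal{T}$, and no net in $\mathcal{T}$ converges pointwise to the identity. This completes the proof of Theorem \ref{main1}.

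\section{Application: Whitney spaces without bases}

Theorem \ref{main1} needed two unequal clusters inside every cell. To exclude a basis, it is enough that such pairs of clusters occur infinitely often.

\begin{definition}
A compact set $K\subset\mathbb{R}^n$ has a \emph{block of order $M$} if there are a point $x^0$ and positive numbers
\begin{equation*}
\rho\leq\tfrac12,\qquad h\leq\rho^M,\qquad\varepsilon\leq h^M,\qquad\delta\leq\varepsilon^M,
\end{equation*}
such that the following hold, with $y\equiv(x_1-x^0_1)/h$.
\begin{enumerate}
\item Every $x\in K$ with $|x-x^0|_\infty\leq\rho$ satisfies $|y|<2\varepsilon$ or $|y-1|<2\delta$.
\item Every point $x^0+(hy,0,\dots,0)$ with $y\in[0,\varepsilon]\cup[1,1+\delta]$ is at distance less than $\delta^M$ from $K$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{nobasis}
If $K$ has blocks of arbitrarily large order, then $C^\infty(K)$ has no basis.
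\end{proposition}

We use the theorem of Dynin and Mityagin that every basis of a nuclear Fr\'echet space is absolute, see \cite[Theorem 28.12]{MeVo}. Suppose that $\{e_\nu\}$ is a basis of $C^\infty(K)$, with coefficient functionals $\xi_\nu$. The theorem provides constants $C_p$ and a nondecreasing function $q(p)\geq p$ such that
\begin{equation}\label{absolute}
\sum_\nu|\xi_\nu(f)|\,\|e_\nu\|_p\leq C_p\|f\|_{q(p)}.
\end{equation}
Choose the parameters afresh:
\begin{equation*}
c\equiv q(0),\quad a\equiv c+1,\quad k\equiv2c+1,\quad b\equiv q(k+1)+1,\quad d\equiv a+b+k.
\end{equation*}
Fix a block whose order $M$ is large. Implied constants below are independent of $M$ and of the block.

\subsection{Three families of functionals}

Let $\mu$ be counting measure on the $2d$ nodes
\begin{equation*}
\varepsilon i/d\quad\text{and}\quad1+\delta i/d,\qquad0\leq i<d.
\end{equation*}
For each node $y$, choose a point of $K$ within $\delta^M$ of $x^0+(hy,0,\dots,0)$. Given $e\in C^\infty(K)$, let $E$ be the polynomial of degree less than $2d$ whose value at each node is the value of $e$ at the chosen point. Define:
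\begin{itemize}
\item $A_j(e)$, the coefficient of $y^j$ in $E$, for $j<2d$;
\item $L_j(e)$, the divided difference of $E$ on the first $j+1$ left nodes, for $j<d$;
\item $R_j(e)$, the divided difference of $E$ on the first $j+1$ right nodes, for $j<d$.
\end{itemize}
Each of these is integration against a density in $L^2(\mu)$ with $j$ vanishing moments. For $j\geq d$, the density of $A_j$ is an Alpert function of order $d$ on $Q=[-\frac12,\frac32]$, satisfying additional moment conditions. The densities of $L_j$ and $R_j$ live on a single child of $Q$.

\begin{lemma}\label{functionals}
For large $M$ we have
\begin{equation*}
|A_j(e)|\lesssim h^j\|e\|_{2d},\qquad|L_j(e)|\lesssim\varepsilon^{-j}\|e\|_0,\qquad|R_j(e)|\lesssim\min\left\{\delta^{-j}\|e\|_0,\ \|e\|_{j+1}\right\}.
\end{equation*}
\end{lemma}

\begin{proof}
The bounds in terms of $\|e\|_0$ follow from the spacing of the nodes.

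Let $F$ be an extension of $e$. The divided differences of order $j$ of $y\mapsto F(x^0+(hy,0,\dots,0))$ are $O(h^j\|F\|_{C^j})$. By Newton's formula, the coefficient of $y^j$ in the interpolation polynomial of this function is a bounded combination of divided differences of order at least $j$.

Passing to the chosen points of $K$ changes each value by $O(\delta^M\|F\|_{C^1})$. It therefore changes each divided difference by $O(\delta^{M-2d}\|F\|_{C^1})$, and $\delta^{M-2d}\leq h^{2d}$ for large $M$. This gives the other two bounds.
\end{proof}

Let $\chi$ be a standard cutoff that equals $1$ for $|x-x^0|_\infty\leq\rho/2$ and is supported in $|x-x^0|_\infty\leq\rho$. For a polynomial $f$, let $[f]$ be the restriction of $f(y)\chi(x)$ to $K$. Write $[f]=[f]_0+[f]_1$ for its parts on $|y|<2\varepsilon$ and on $|y-1|<2\delta$.

Suppose that $|f|\lesssim1$, that $f$ has degree $r\leq d$, and that $f$ vanishes to order $\beta\geq b$ at $0$ and to order $\alpha\geq a$ at $1$. Using $\chi$ alone, or a further cutoff in $y$ at scale $\varepsilon$ or $\delta$, we get for each fixed $s$
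\begin{equation}\label{norms}
\|[f]\|_s\lesssim\rho^{-s}h^{-r},\qquad\|[f]_0\|_s\lesssim h^{-s}\varepsilon^{\beta-s},\qquad\|[f]_1\|_s\lesssim h^{-s}\delta^{\alpha-s}.
\end{equation}
Let $E_\nu$ be the polynomial associated with $e_\nu$.

\begin{lemma}\label{three}
For $f$ as above and large $M$, each of the sums
\begin{align*}
&\sum_\nu|\xi_\nu([f])|\,|A_j(e_\nu)|,&&r<j<2d,\\
&\sum_\nu|\xi_\nu([f])|\,|E_\nu^{(j)}(0)|,&&j<\beta-c,\\
&\sum_\nu|\xi_\nu([f])|\,|E_\nu^{(j)}(1)|,&&j<\alpha-c,\ j\leq k,
\end{align*}
is $O(h^{1/2})$.
\end{lemma}

\begin{proof}
We combine \eqref{absolute}, \eqref{norms} and Lemma \ref{functionals}. For large $M$ we have $\rho^{-q(2d)}\leq h^{-1/2}$. So the first sum is $O(h^{j-r-1/2})$ for every $j<2d$. This proves the first claim, and it also gives
\begin{equation*}
\sum_\nu|\xi_\nu([f])|\,|E_\nu|\lesssim h^{-d-1}.
\end{equation*}
Now $E_\nu^{(j)}(0)/j!-L_j(e_\nu)$ and $E_\nu^{(j)}(1)/j!-R_j(e_\nu)$ are both $O(\varepsilon|E_\nu|)$. In the other two sums we may therefore replace the derivatives by $L_j(e_\nu)$ and $R_j(e_\nu)$, at the cost of an error $O(\varepsilon h^{-d-1})$.

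For $L_j$, use \eqref{absolute} with $p=0$. This gives the bound
\begin{equation*}
\varepsilon^{-j}h^{-c}\left(\varepsilon^{\beta-c}+\delta^{\alpha-c}\right)\lesssim h^{-c}\left(\varepsilon+\delta\varepsilon^{-d}\right).
\end{equation*}
For $R_j$, use $p=0$ on $[f]_1$ and $p=k+1$ on $[f]_0$. Since $q(k+1)=b-1$, this gives the bound
\begin{equation*}
\delta^{-j}h^{-c}\delta^{\alpha-c}+h^{1-b}\varepsilon^{\beta-b+1}\lesssim h^{-c}\delta+h^{-b}\varepsilon.
\end{equation*}
All of these quantities are $O(h^{1/2})$ when $M$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{nobasis}}

The argument is modelled on the characterization of differential operators by iterated commutators. Let $f_0(y)=y^b(y-1)^a$, and define polynomials in a new variable $t$ by
\begin{equation*}
X_\nu(t)\equiv\xi_\nu\left(\left[(y-t)^kf_0(y)\right]\right),\qquad\Phi_\nu(t)\equiv E_\nu(t)X_\nu(t).
\end{equation*}
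The degree of $\Phi_\nu$ is less than $2d+k$. Expanding about $0$ and about $1$ gives
\begin{equation*}
X_\nu(t)=\sum_{i=0}^k\binom ki(-t)^{k-i}\xi_\nu\left([y^if_0]\right)=\sum_{i=0}^k\binom ki(1-t)^{k-i}\xi_\nu\left([(y-1)^if_0]\right).
\end{equation*}
We consider three groups of linear functionals of $\Phi_\nu$.
\begin{enumerate}
\item The coefficients of $t^l$ with $l>d$. By the first expansion, these are combinations of products $\xi_\nu([y^if_0])A_j(e_\nu)$ with $j=l-k+i>a+b+i$.
\item The derivatives at $0$ of order $l<b+k-c$. By the first expansion, these are combinations of products $\xi_\nu([y^if_0])E_\nu^{(j)}(0)$ with $j=l-k+i<b+i-c$.
\item The derivatives at $1$ of order $l<a+k-c$. By the second expansion, these are combinations of products $\xi_\nu([(y-1)^if_0])E_\nu^{(j)}(1)$ with $j=l-k+i<a+i-c$. Here $j\leq k$, since $a=c+1$.
\end{enumerate}
By Lemma \ref{three}, the sum over $\nu$ of the modulus of each of these functionals is $O(h^{1/2})$.

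Groups (2) and (3) together contain $a+b+2k-2c=d+1$ functionals. So a polynomial annihilated by all three groups has degree at most $d$ and has $d+1$ zeros, and it vanishes identically. By equivalence of norms in finite dimensions,
\begin{equation*}
\sum_\nu|\Phi_\nu|\lesssim h^{1/2}.
\end{equation*}
For polynomials of bounded degree we have $|E|\,|X|\lesssim|EX|$, by compactness. The coefficient of $t^k$ in $X_\nu$ is $\pm\xi_\nu([f_0])$. Hence
\begin{equation*}
\Big|\sum_\nu\xi_\nu([f_0])E_\nu\Big|\leq\sum_\nu|\xi_\nu([f_0])|\,|E_\nu|\lesssim h^{1/2}.
\end{equation*}

On the other hand, $\sum_\nu\xi_\nu([f_0])e_\nu=[f_0]$. So the polynomial on the left is the one associated with $[f_0]$. It equals $f_0$ up to an error $O(\delta^{M-2d}/h)$ in the coefficients, and $|f_0|\geq1$. Since $h\leq2^{-M}$, this is a contradiction for large $M$. Proposition \ref{nobasis} is proved.

\subsection{Proof of Theorem \ref{main2}}

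For part (1), note that being $k$-regular and having a block of order $M$ are both open conditions in the Hausdorff metric.

Both conditions are also dense. Indeed, any compact set can be approximated by a finite set. Replacing each point by a tiny cube gives a $k$-regular set. Replacing one point by the two segments of a block, with $\rho$ tiny, gives a set with a block of order $M$.

By Baire's theorem, a typical compact set satisfies both conditions for all $k$ and $M$. Propositions \ref{regular} and \ref{nobasis} now give part (1).

For parts (2) and (3), let $M\geq3$ and put
\begin{equation*}
\rho_M=2^{-M-2},\qquad h_M=\rho_M^M,\qquad\varepsilon_M=h_M^M,\qquad\delta_M=\varepsilon_M^M,
\end{equation*}
\begin{equation*}
B_M\equiv2^{-M}+h_M\left([0,\varepsilon_M]\cup[1,1+\delta_M]\right).
\end{equation*}
The set $\{0\}\cup\bigcup_MB_M$ is perfect and has a block of order $M$ at $x^0=2^{-M}$. The set
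\begin{equation*}
\left([0,1]\times[-1,0]\right)\cup\bigcup_M\left(B_M\times[0,4\rho_M]\right)
\end{equation*}
is the closure of a Jordan domain with rectifiable boundary. It has a block of order $M$ at $x^0=(2^{-M},2\rho_M)$. Proposition \ref{nobasis} applies to both sets, and this completes the proof of Theorem \ref{main2}.

\begin{remark}
The proof of Proposition \ref{nobasis} uses only \eqref{absolute} and the expansion $f=\sum_\nu\xi_\nu(f)e_\nu$. Both pass to complemented subspaces, with $e_\nu$ replaced by its projection. So none of the spaces in Theorem \ref{main2} is a complemented subspace of a nuclear Fr\'echet space with a basis. In particular, these examples do not decide whether every complemented subspace of the space $s$ of rapidly decreasing sequences has a basis. We also leave open whether the bounded approximation property can fail when $K$ is the closure of an open set.
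\end{remark}

\end{document}
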